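# Gibbs sampling of rare sums: spectral gaps independent of rarity, and the mixing time of the knapsack walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gudmundsson and Hult proposed computing $\mathbb P(Y_1+\dots+Y_n\ge a)$ by running a Gibbs sampler on the rare event itself. We prove convergence bounds for this sampler that do not deteriorate as the event becomes rare. At large-deviation thresholds it relaxes in $O(1)$ sweeps for every bounded step law and, up to permutation of the coordinates, for every continuous regularly varying step law with finite mean. For weighted fair bits the sampler is the random walk on 0‑1 knapsack solutions. We show that this walk has spectral gap $\Omega(n^{-2})$ and mixes in $O(n^2\log^2 n)$ steps. This improves the $O(n^{9/2+\varepsilon})$ bound of Morris and Sinclair and is optimal up to logarithms. The main tool is a dimension-free inequality for slabs of the discrete cube with arbitrary weights.

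## 1. Introduction

Let $Y_1,\dots,Y_n$, $n\ge2$, be independent real random variables with joint law $\mu=\bigotimes_i\mu_i$. Put
$$S(x)=\sum_i x_i,\qquad A=\{S\ge a\},\qquad p=p(a)=\mu(A)>0,\qquad \pi=\mu(\cdot\mid A).$$
A step of the Gibbs sampler picks a uniformly random coordinate and redraws it from its conditional law under $\pi$. The kernel is $\mathsf P=\frac1n\sum_i\Pi_i$, where $\Pi_i$ is conditional expectation under $\pi$ given all coordinates but the $i$th. Define
$$\mathcal E(f)=\sum_i\pi\big((f-\Pi_if)^2\big),\qquad t_{\rm rel}=\sup_f\frac{\operatorname{Var}_\pi f}{\mathcal E(f)}.$$
The spectral gap of $\mathsf P$ is $1/(n\,t_{\rm rel})$. Thus $t_{\rm rel}$ is the relaxation time measured in *sweeps* of $n$ steps. Throughout, $C$ denotes an absolute constant that may change from line to line.

### Previous results

**Heavy tails.** Gudmundsson and Hult [1] use these updates in randomly ordered sweeps. They prove uniform ergodicity with minorization constant $p/n!$. They also show that their estimator of $1/p$, started in stationarity, has small normalized variance when the one-big-jump approximation is accurate. That variance bound does not decrease with the length of the run.

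**Knapsack.** For $w_i,b\ge0$ let $\Omega=\{x\in\{0,1\}^n:\sum_i w_ix_i\le b\}$. With $Y_i=-w_ix_i$ and fair bits $x_i$, the sampler is the lazy single-flip walk on $\Omega$.

Dyer et al. [2] proved a subexponential mixing bound. Morris and Sinclair [3] proved the upper bound $O(n^{9/2+\varepsilon})$ and a worst-case lower bound $\tilde\Omega(n^2)$. Closing this gap is recorded as an open problem in [4, §1.6].

The preprint [5] claims $O(n^3)$. It relies on the assertion that fixing all but $k$ coordinates leaves at most $(2|\Omega|)^{k/n}$ solutions, which fails for the example in §4.1.

**Monotone events.** For increasing subsets of the uniform cube, Fei and Ferreira Pinto [4] proved $t_{\rm rel}\le2/p$. Chen, with an appendix by Peres [6], obtained the mixing bound $O(p^{-1}\log(e/p)\,n\log n)$. These bounds are effective only when the event is not rare.

### New results

The first theorem assumes no density, convexity or identical distribution.

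**Theorem 1.**

(i) If each $Y_i$ takes values in an interval of length $w$, then
$$t_{\rm rel}\le C\,\frac{p(a-2w)}{p(a+w)}.$$

(ii) If $\mathbb P(S(Y)\ge a\mid Y_i,Y_j)\le\Theta p$ almost surely for all $i\ne j$, then $t_{\rm rel}\le C\Theta n$. In particular, if each $\mu_i$ has an atom of mass at least $\eta$ at the top of its support, then $t_{\rm rel}\le Cn/\eta^2$ for every $a$.

**Corollary 2.** Let the $Y_i$ be i.i.d. and bounded, with essential supremum $y^*$, and let $\varepsilon>0$. There is $C'=C'(\mu_1,\varepsilon)$ such that $t_{\rm rel}\le C'$ for all $n\ge C'$ and all $a\le n(y^*-\varepsilon)$.

**Theorem 3.** For all weights and capacities, the knapsack walk has spectral gap at least $1/(Cn^2)$. From any starting point it is within total variation distance $\varepsilon$ of uniform after
$$Cn^2\big(\log^2n+\log(1/\varepsilon)\big)$$
steps. There are instances whose inverse gap and mixing time are $\Omega(n^2/\log n)$.

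The worst-case mixing time is therefore $\tilde\Theta(n^2)$.

The last theorem treats the heavy-tailed setting of [1]. Write $M(x)=\max_ix_i$ and $p_{\max}=\mu(M\ge a)$.

**Theorem 4.** Let the $Y_i\ge0$ be i.i.d. with finite mean $\bar y$ and a continuous tail function satisfying $\bar F(2t)\ge c_0\bar F(t)$ for all $t\ge0$, where $0<c_0<1$. Let $0<\varepsilon\le1$. There is $C'=C'(c_0,\varepsilon)$ such that, for all $n$ and all $a\ge(1+\varepsilon)n\bar y$, we have $p\le C'p_{\max}$ and
$$\operatorname{Var}_\pi f\le C'\mathcal E(f)\quad\text{for every permutation-invariant }f\in L^2(\pi).$$
If the sampler $(X_t)$ starts from $\mu(\cdot\mid M\ge a)$ and runs for $T$ sweeps, then the estimator of [1] satisfies
$$\mathbb E(p\hat q-1)^2\le\frac{C'}{T}\Big(\frac p{p_{\max}}-1\Big),\qquad\text{where }\ \hat q=\frac1{nT\,p_{\max}}\sum_{t<nT}\mathbf 1\{M(X_t)\ge a\}.$$

Continuous regularly varying tails satisfy the doubling condition. The restriction to symmetric $f$ corresponds to the random permutation step in [1].

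Some hypothesis on the laws is necessary. Take $n-1$ fair bits, one variable equal to $n-1$ with probability $2^{-n}$ and $0$ otherwise, and $a=n-1$. The state $(1,\dots,1,0)$ has $\pi$-mass about $2/3$ and is left with probability at most $2^{-n}$ per step.

**Scope.** We analyse the random-scan sampler. Theorem 4 does not cover lognormal or Weibull tails. We make no claim to outrun specialised methods such as importance sampling [7] or the recent knapsack counting algorithms [8].

**Method.** As in [3], we join two feasible points inside the cube of their hybrids and use the complementary hybrid to count congestion. In place of canonical paths, we represent the middle of that cube as a function of independent random clocks and tensorize over the clocks. This avoids paying for the length of a path. The clocks are those of Rosén's order sampling [9]. Theorem 4 has a separate, multiscale proof.

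### Standard facts

Write $\operatorname{Ent}f=\mathbb Ef\log f-\mathbb Ef\log\mathbb Ef$, and let $\mathrm{KL}$ denote relative entropy.

**(F1)** On a product space, variance and entropy are at most the sum of their expected one-coordinate versions [10].

**(F2)** For $f\ge0$, $\ \mathbb E[fg]\le\operatorname{Ent}f+\mathbb Ef\cdot\log\mathbb E\exp g$ [10].

**(F3)** For $q>2$, $\ \operatorname{Var}Z+\operatorname{Ent}(Z^2)\le C_q\|Z-\mathbb EZ\|_q^2$. Indeed, with $Z_0=Z-\mathbb EZ$, Rothaus' lemma [11] states that $\operatorname{Ent}(Z^2)\le\operatorname{Ent}(Z_0^2)+2\operatorname{Var}Z$. Jensen's inequality gives
$$\operatorname{Ent}(Z_0^2)\le\tfrac q{q-2}\|Z_0\|_2^2\log\big(\|Z_0\|_q^2/\|Z_0\|_2^2\big)\le\tfrac q{q-2}\|Z_0\|_q^2.$$

**(F4)** Let $\mathcal L$ be a bounded reversible jump generator, and let $W$ be bounded above and away from zero. Then
$$\langle f^2,-\mathcal LW/W\rangle\le\langle f,-\mathcal Lf\rangle .$$
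This is the usual Lyapunov inequality [12]. It follows by integrating
$$\Big(\frac{f(x)^2}{W(x)}-\frac{f(y)^2}{W(y)}\Big)(W(x)-W(y))\le(f(x)-f(y))^2.$$

**(F5)** Consider a product of finite probability spaces in which every atom of every factor has mass at least $\lambda$. Let $\mathsf T$ resample each coordinate independently with probability $1/2$. If $q>2$ and $(q-1)^{-1/2}\lambda^{1/2-1/q}\ge1/2$, then $\|\mathsf Tg\|_q\le\|g\|_2$ [13, Ch. 10].

## 2. An inequality for weighted slabs

Let $m\ge1$, let $w_1,\dots,w_m>0$, and put $w_*=\max_i w_i$. On $\{-1,1\}^m$ define the *level* $\ell(\sigma)=\frac12\sum_i w_i\sigma_i$. Let $\sigma^j$ be $\sigma$ with coordinate $j$ flipped, and let $\nabla_jf(\sigma)=f(\sigma^j)-f(\sigma)$. The energy of the upward edges leaving a set $B$ is
$$\mathcal D(B)=\mathcal D_f(B)=\sum_{\sigma\in B}\ \sum_{j:\sigma_j=-1}(\nabla_jf(\sigma))^2 .$$
For $s\ge0$ put
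$$\Lambda=\{|\ell|\le s\},\qquad U_i=\{\sigma:\sigma_i=1,\ 0\le\ell(\sigma)\le s+w_i\},\qquad U=\bigcup_iU_i.$$

**Proposition 5.** For every real function $f$ on the cube the following hold.

(a) $\displaystyle\sum_{\sigma\in\Lambda}(f(\sigma)-f(-\sigma))^2\le C\Big[\mathcal D(\Lambda)+\sum_i\mathcal D(U_i)\Big]$.

(b) If $2s\ge w_*$, the left side of (a) is at most $C\,\mathcal D(\Lambda\cup U)$.

(c) Let $n\ge\max(m,2)$. If $\psi\ge0$ has average $1$ over the cube and is positive on $\Lambda$, then
$$\sum_\Lambda f^2\log\psi\le C\Big[n\mathcal D(\Lambda)+\sum_i\mathcal D(U_i)+\log n\sum_\Lambda f^2+\frac1n\sum_Uf^2\Big].$$

We rescale so that $\sum_i w_i^2=1$. A small increase in $s$ changes none of the sets, so we may assume that $s>0$ and that no vertex has $|\ell|=s$. Define
$$R(t)=\sum_jw_j\min(w_j,t),\qquad\delta=\min(s,\tfrac14),\qquad\kappa=\frac\delta{R(\delta)}.$$
For $0<t\le1$ we have $t\le R(t)\le\min(1,t\sqrt m)$. Hence $m^{-1/2}\le\kappa\le1$.

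An edge $e$ in direction $j$ has weight $w_e=w_j$ and endpoints $e^\pm$, with $\ell(e^+)=\ell(e^-)+w_e$. We say that $e$ *crosses* $h$ if $\ell(e^-)<h\le\ell(e^+)$. Put
$$G_g(h)=\sum_{e\text{ crosses }h}w_e\,g(e^+)^2.$$

### 2.1 From the slab to its central hyperplane

**Lemma 6.** For every $g$, $\ \sum_\Lambda g^2\le C\big(\kappa\,G_g(0)+\mathcal D_g(\Lambda)\big)$.

*Proof.* Write $G=G_g$, $\ G^*=\sup_{|h|\le s}G(h)$, $\ D=\mathcal D_g(\Lambda)$ and $\mathcal N=\sum_\Lambda g^2$.

Let $0<t\le\min(s,1)$, and let $I$ be $[-t,0)$ or $[0,t)$. An edge with an endpoint at a level in $I$ either crosses an end of $I$, or has both endpoints at levels in $I$. In the second case it crosses a subinterval of $I$ of length $w_e$. Summing over all edges with an endpoint at a level in $I$,
$$\sum_ew_e\min(w_e,t)\,g(e^+)^2\le2tG^*+\int_IG(h)\,dh\le3tG^*.$$
At every vertex, the numbers $w_e\min(w_e,t)$ of the incident edges add up to $R(t)$. At lower endpoints use $g(e^-)^2\le2g(e^+)^2+2(g(e^+)-g(e^-))^2$. Adding the two choices of $I$ gives
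$$\sum_{-t\le\ell<t}g^2\le18\frac t{R(t)}G^*+2D.\tag{1}$$

Next we compare different levels. Since $\sum_jw_j\sigma_j=2\ell(\sigma)$, for $h<h'$ we have the identity
$$G(h')-G(h)=\sum_{h\le\ell(\sigma)<h'}\Big[\sum_{j:\sigma_j=-1}w_j\big(g(\sigma^j)^2-g(\sigma)^2\big)-2\ell(\sigma)g(\sigma)^2\Big].$$
By Cauchy–Schwarz and $\sum_j w_j^2=1$,
$$\sum_{\sigma\in\Lambda}\sum_{j:\sigma_j=-1}w_j\,|g(\sigma^j)^2-g(\sigma)^2|\le2\sqrt{\mathcal ND}+D.$$
Apply the identity between $0$ and a level in $[-s,s]$. In both directions the term containing $\ell$ decreases $G$ as we move away from $0$. Therefore both $G^*$ and $\sum_\Lambda|\ell|g^2$ are at most $G(0)+2\sqrt{\mathcal ND}+D$.

By (1) with $t=\min(s,1)$,
$$\mathcal N\le18G^*+2D+\sum_\Lambda|\ell|g^2.$$
Absorbing the term $\sqrt{\mathcal ND}$ yields $\mathcal N+G^*\le C(G(0)+D)$. If $s\ge1/4$, then $\kappa\ge1/4$ and the lemma follows. Otherwise use (1) with $t=s=\delta$. ∎

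### 2.2 Independent clocks

Let $\tau_1,\dots,\tau_m$ be independent, with
$$\mathbb P(\tau_i\le t)=\frac{\exp(tw_i/2)}{2\cosh(tw_i/2)},\qquad t\in\mathbb R.$$
Switch coordinate $i$ from $-1$ to $1$ at time $\tau_i$. This traces a random increasing path $\Gamma$ from the bottom of the cube to the top.

Put $H(t)=\prod_i\cosh(tw_i/2)$. Concavity of $x\mapsto\log\cosh\sqrt x$, together with $\cosh x\le\exp(x^2/2)$, gives
$$\cosh(t/2)\le H(t)\le\exp(t^2/8).$$
If the edge $e$ has midpoint level $\bar\ell$, conditioning on its clock gives
$$\mathbb P(e\in\Gamma)=2^{-m-1}w_e\int_{\mathbb R}\frac{\exp(t\bar\ell)}{\cosh(tw_e/2)\,H(t)}\,dt.$$
By symmetry in $t$, the integral is at least $\int\exp(-t^2/4)\,dt\ge2$. If $e$ crosses a level in $[0,\delta]$, then $|\bar\ell|\le\frac14+\frac{w_e}2$, and the integrand is at most $4\exp(-|t|/4)$. For such edges,
$$2^{-m}w_e\le\mathbb P(e\in\Gamma)\le16\cdot2^{-m}w_e.\tag{2}$$

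For $h\in[0,\delta]$ let $\zeta_h$ be the first vertex of $\Gamma$ with $\ell\ge h$. Since $\sum_i w_i\ge1$, this vertex exists and is the upper endpoint of the unique edge of $\Gamma$ that crosses $h$. By (2),
$$G_g(h)\le2^m\,\mathbb Eg(\zeta_h)^2\le16\,G_g(h).\tag{3}$$
Define
$$Z=\frac1\delta\int_0^\delta f(\zeta_h)\,dh,\qquad c=\mathbb EZ.$$

The edges of $\Gamma$ between $\zeta_0$ and $\zeta_\delta$ have $\ell(e^-)\in[0,\delta)$ and total weight at most $2$. By Cauchy–Schwarz, summing over these edges,
$$(Z-f(\zeta_0))^2\le2\sum_e\frac{(f(e^+)-f(e^-))^2}{w_e}.$$
So (2) gives $2^m\mathbb E(Z-f(\zeta_0))^2\le32\,\mathcal D(\Lambda)$. Combining this with Lemma 6 and (3), every $L$-Lipschitz function $\Phi:\mathbb R\to\mathbb R$ satisfies
$$\sum_\Lambda\Phi(f)^2\le C\big(2^m\kappa\,\mathbb E\Phi(Z)^2+L^2\mathcal D(\Lambda)\big).\tag{4}$$

**Lemma 7.** There are numbers $\omega_i\in[0,2]$ with $\sum_i\omega_i\le1+w_*/\delta$ such that
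$$2^m\kappa\big[\operatorname{Var}Z+\operatorname{Ent}((Z-c)^2)\big]\le C\Big[\mathcal D(U)+\sum_i\omega_i\mathcal D(U_i)\Big].$$

*Proof.* Put $\tilde w_i=\min(w_i,\delta)$ and
$$\omega_i=\frac{\tilde w_i^2(\delta+w_*)}{\delta R(\delta)}.$$
The bound on $\sum_i\omega_i$ follows from $\sum_i\tilde w_i^2\le R(\delta)$. The bound $\omega_i\le2$ follows from $\min(w_*,\delta)(\delta+w_*)\le2\delta w_*$ and $w_*\min(w_*,\delta)\le R(\delta)$.

*Moving one clock.* Fix $i$ and all clocks except $\tau_i$. Then $Z$ is a step function of $\tau_i$, with jumps only at the times $\tau_j$, $j\ne i$.

Let $\xi=\xi(j)$ be the vertex with $\xi_i=\xi_j=-1$ whose other coordinates take their values at time $\tau_j$. When $\tau_i$ increases past $\tau_j$, the path $\Gamma$ changes in one square only:
$$\xi\to\xi^i\to\xi^{ij}\qquad\text{becomes}\qquad\xi\to\xi^j\to\xi^{ij}.$$
The vertex $\zeta_h$ can change only if $\ell(\xi)<h\le\ell(\xi^{ij})$. In that case:

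- its old value is $\xi^i$ if $(\xi,\xi^i)$ crosses $h$, and $\xi^{ij}$ otherwise;
- its new value is $\xi^j$ if $(\xi,\xi^j)$ crosses $h$, and $\xi^{ij}$ otherwise.

Let $\alpha_j$ and $\beta_j$ be the fractions of $[0,\delta]$ crossed by $(\xi,\xi^i)$ and $(\xi,\xi^j)$ respectively. The jump of $Z$ at $\tau_j$ has size at most
$$J_j=\alpha_j|\nabla_jf(\xi^i)|+\beta_j|\nabla_if(\xi^j)|.$$

We have $\alpha_j\le\tilde w_i/\delta$. If $\alpha_j>0$, then $0\le\ell(\xi^i)<\delta+w_i$, so $\xi^i\in U_i$. As $j$ varies, the edges $(\xi^i,\xi^{ij})$ form one increasing path. Hence
$$\sum_{j:\alpha_j>0}w_j\le2(\delta+w_*).$$
Similarly $\beta_j\le\tilde w_j/\delta$, and $\beta_j>0$ implies $\xi^j\in U$. The edges $(\xi,\xi^j)$ also form one increasing path, so $\sum_j\beta_j\le1$.

*Tensorization.* Put $\lambda_j=\exp(-7w_i|\tau_j|/16)$ and $K_i=\sum_{j\ne i}\lambda_jJ_j$. Then
$$|Z(\tau_i)-Z(0)|\le K_i\exp(7w_i|\tau_i|/16).$$
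The variable $w_i\tau_i$ has density at most $\exp(-|x|)$, and $\frac94\cdot\frac7{16}<1$. So (F3) with $q=9/4$, followed by (F1), gives
$$\operatorname{Var}Z+\operatorname{Ent}((Z-c)^2)\le C\sum_i\mathbb EK_i^2.\tag{5}$$

*Bounding $\mathbb EK_i^2$.* By Cauchy–Schwarz and the bounds on $\alpha_j,\beta_j$,
$$K_i^2\le\frac{4\tilde w_i^2(\delta+w_*)}{\delta^2}\sum_{j:\alpha_j>0}\lambda_j^2\frac{(\nabla_jf(\xi^i))^2}{w_j}+2\sum_{j:\beta_j>0}\lambda_j^2\frac{\tilde w_j}\delta(\nabla_if(\xi^j))^2.$$
Fix $j$ and a value $\xi$ of $\xi(j)$ for which $\alpha_j+\beta_j>0$. The centre of the square has level $\bar\ell$ with $|\bar\ell|\le\frac14+\frac{w_i+w_j}2$. Therefore
$$\mathbb E[\lambda_j^2;\,\xi(j)=\xi]=2^{-m}w_j\int_{\mathbb R}\frac{\exp\big(t\bar\ell-\frac78w_i|t|\big)\cosh(tw_i/2)}{\cosh(tw_j/2)\,H(t)}\,dt\le64\cdot2^{-m}w_j,$$
because the integrand is at most $4\exp(-|t|/8)$. Summing over $j$ and $\xi$,
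$$2^m\mathbb EK_i^2\le C\frac{\tilde w_i^2(\delta+w_*)}{\delta^2}\mathcal D(U_i)+C\frac{R(\delta)}\delta\sum_{\sigma\in U:\ \sigma_i=-1}(\nabla_if(\sigma))^2.$$
Multiply by $\kappa$, sum over $i$, and use (5). ∎

### 2.3 Proof of Proposition 5

Let $\mathcal Q=\mathcal D(\Lambda)+\mathcal D(U)+\sum_i\omega_i\mathcal D(U_i)$. Lemma 7 and (4) with $\Phi(x)=x-c$ give
$$\sum_\Lambda(f-c)^2\le C\mathcal Q.\tag{6}$$
Since $\Lambda=-\Lambda$ and $\omega_i\le2$, this proves (a). If $2s\ge w_*$, then $\sum_i\omega_i\le5$, which proves (b).

For (c), let $u=\max\{0,\log(\psi/n^2)\}$. Then
$$0\le u\le n,\qquad\log\psi\le u+2\log n,\qquad\sum_{u>0}\exp u\le2^m/n^2.$$
It suffices to bound $c^2\sum_\Lambda u$ and $\sum_\Lambda(f-c)^2u$.

By (3), $\ 2^mc^2\le16\sup_{0\le h\le\delta}G_f(h)\le16\sqrt m\sum_Uf^2$. Hence $c^2\sum_\Lambda u\le\frac{16}n\sum_Uf^2$.

If $\mathcal Q=0$, the second quantity vanishes by (6). Otherwise put $v=\mathcal Q/(2^m\kappa)$ and
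$$\Phi(x)=(x-c)\sqrt{\min\{n,\ \log(3+(x-c)^2/v)\}}.$$
This function is $(\sqrt n+1)$-Lipschitz. By (F2) and Lemma 7,
$$\mathbb E\Phi(Z)^2\le\operatorname{Ent}((Z-c)^2)+\operatorname{Var}Z\cdot\log(3+\operatorname{Var}Z/v)\le Cv.$$
According as $u\le\log(3+(f-c)^2/v)$ or not, one of the two terms on the right below bounds the left side:
$$(f-c)^2u\le\Phi(f)^2+nv\,\mathbf 1_{u>0}\exp u.$$
By (4), the first term sums over $\Lambda$ to at most $C(\mathcal Q+n\mathcal D(\Lambda))$. The second sums to at most $\mathcal Q/(n\kappa)\le\mathcal Q$. This proves (c). ∎

## 3. Proofs of Theorem 1 and Corollary 2

Extend $f$ by zero outside $A$. Let $X,X'$ be independent with law $\mu$, and condition on all the unordered pairs $\{X_i,X_i'\}$. On the coordinates where $X_i\ne X_i'$, put
$$w_i=|X_i-X_i'|,\qquad\sigma_i=\operatorname{sign}(X_i-X_i').$$
Then $\sigma$ is uniform on a cube, $X$ is a function of $\sigma$, and $X'$ is the same function of $-\sigma$. The case $X=X'$ contributes nothing below. With $s=\frac12(S(X)+S(X'))-a$,
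$$S(X)=a+s+\ell(\sigma),\qquad S(X')=a+s-\ell(\sigma).$$
Thus $X,X'\in A$ exactly when $s\ge0$ and $\sigma\in\Lambda$. If $s\ge0$ and $\sigma\in U_i$, then $X\in A$ and the following event occurs:
$$\mathcal B_i=\{X_i>X_i',\ \ S(X')-X_i'+X_i\ge a\}.$$

Let $X^{(j)}$ be $X$ with its $j$th coordinate replaced by $X_j'$. For an event $\mathcal B$ put
$$I(\mathcal B)=\sum_j\mathbb E\big[(f(X^{(j)})-f(X))^2;\ X\in A,\ X_j'>X_j,\ \mathcal B\big].$$
Suppose that $\mathbb P(\mathcal B\mid X,X_j')\le\beta$ on $\{X_j'>X_j\}$ for every $j$. Then
$$I(\mathcal B)\le\beta\,p\,\mathcal E(f).\tag{7}$$
To see this, fix the coordinates of $X$ other than $j$. Let $\alpha\le1$ be the $\mu_j$-measure of the section of $A$, and let $V$ be the conditional variance of $f$ on that section. The $j$th term of $I(\mathcal B)$ is at most $\beta\,\mathbb E[\alpha^2V]$. The $j$th term of $p\,\mathcal E(f)$ equals $\mathbb E[\alpha V]$.

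**Part (i).** If $S(X)\ge a+w$ and $X'\in A$, then $2s\ge w\ge w_*$. On $\Lambda\cup U$ we have $X\in A$ and $S(X')\ge a-w$. Averaging Proposition 5(b) gives
$$p(a+w)\,p\operatorname{Var}_\pi f\le\mathbb E\big[(f(X)-f(X'))^2;\ S(X)\ge a+w,\ X'\in A\big]\le C\,I(\{S(X')\ge a-w\}).$$
Resampling $X_j'$ changes $S(X')$ by at most $w$. So (7) applies with $\beta=p(a-2w)$.

**Part (ii).** Averaging Proposition 5(a) gives
$$2p^2\operatorname{Var}_\pi f\le C\Big[I(\{X'\in A\})+\sum_iI(\mathcal B_i)\Big].$$
Only indices $j\ne i$ contribute to $I(\mathcal B_i)$. So (7) applies to each of the $n+1$ terms with $\beta=\Theta p$.

Finally, $\mathbb P(S(Y)\ge a\mid Y_i,Y_j)$ is largest when $Y_i$ and $Y_j$ are at the tops of their supports. If this has probability at least $\eta^2$, we may take $\Theta=\eta^{-2}$. ∎

**Proof of Corollary 2.** Let $w>0$ bound the range of $Y_1$, and put $\gamma=\varepsilon/8$. Suppose that $u+\gamma\le n(y^*-4\gamma)$.

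If $S(Y)<u+\gamma$, then at least $2\gamma n/w$ coordinates are at most $y^*-2\gamma$. Resampling a uniformly chosen coordinate from $\mu_1$ then raises the sum by at least $\gamma$ with probability at least
$$c_1=(2\gamma/w)\,\mathbb P(Y_1\ge y^*-\gamma)>0.$$
Resampling preserves $\mu$, so $p(u+\gamma)\ge c_1\big(p(u)-p(u+\gamma)\big)$.

When $4\gamma n\ge w+\gamma$, we may iterate this $\lceil3w/\gamma\rceil$ times starting from $u=a-2w$. This bounds the ratio in Theorem 1(i). ∎

## 4. The knapsack walk

Let $N=|\Omega|$, let $\pi$ be uniform on $\Omega$, and let $\mathbf e_j$ be the $j$th unit vector. Then
$$\mathcal E(f)=\frac1{2N}\sum_{x\in\Omega}\ \sum_{j:x_j=1}(f(x)-f(x-\mathbf e_j))^2.$$

### 4.1 The spectral gap

Theorem 1(ii) with $\eta=1/2$ gives $t_{\rm rel}\le Cn$. This is the gap bound in Theorem 3.

For completeness we give an example for the known lower bound [3]. Take $k=\lfloor\log_2n\rfloor$ items of weight $1$, take $n-k$ items of weight $k$, and let $b=k$. Then $N=2^k+n-k$.

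Let $f$ indicate that one of the first $k$ items is present. Its variance is bounded below, and $\mathcal E(f)=k/(2N)$. So the inverse gap is $\Omega(n^2/\log n)$. The same holds for the mixing time, since $t_{\rm mix}(1/4)\ge(\mathrm{gap}^{-1}-1)\log2$.

### 4.2 An entropy inequality

**Proposition 8.** For every $f:\Omega\to\mathbb R$,
$$\operatorname{Ent}_\pi(f^2)\le Cn\log n\ \mathcal E(f)+C\log^2n\ \pi(f^2).$$

*Proof.* Delete the items heavier than $b$. If some weights are zero, increase them and $b$ slightly without changing $\Omega$. There are now at most $n$ items, with $0<w_i\le b$.

We may assume $f>0$ and $\pi(f^2)=1$. Put $\nu=f^2\pi$, so that the left side is $\mathrm{KL}(\nu\|\pi)$.

We compare with an exponentially tilted product measure, a device also used for counting in [8]. If $b\ge\frac12\sum_i w_i$, put $\theta=0$. Otherwise choose $\theta>0$ so that $\sum_iw_i/(1+e^{\theta w_i})=b$. Put
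$$v_i=\theta w_i,\qquad B=\theta b,\qquad r(x)=B-v\cdot x,\qquad L=4\log n.$$
Then $v_i\le B=\sum_jv_j/(1+e^{v_j})\le n$, and consequently
$$B-1\le\sum_{i:\,v_i\le L/2}\frac{v_i}{1+e^{v_i}}\le B.\tag{8}$$
Call item $i$ *heavy* if $v_i>L$, and *light* otherwise. Let $\rho$ be the product measure
$$\rho(x)=\mathcal Z^{-1}\exp\Big(-\sum_i\min(v_i,L)\,x_i\Big).$$
Its marginals $p_i=\rho(x_i=1)$ lie in $[(1+n^4)^{-1},\frac12]$.

**Step 1: $\pi\le n^C\rho$ pointwise.** If $\theta=0$, then $\Omega$ contains at least half the cube and the claim is clear. Assume $\theta>0$.

For light $i$, take independent uniform points $\phi_i\in\mathbb R/\mathbb Z$ and put $x_i(t)=\mathbf 1\{\phi_i+t\in[0,p_i)\}$. For heavy $i$ put $x_i(t)=0$. By (8), the average of $v\cdot x(t)$ around the circle lies in $[B-1,B]$. Almost surely its jumps have size at most $L$. So the loop visits a state with
$$B-1-L\le v\cdot x\le B,$$
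and every such state lies in $\Omega$.

Each $x(t)$ has law $\rho_0(x)=e^{-v\cdot x}/\mathcal Z_0$ on the states without heavy items, where $\mathcal Z_0=\prod_{\rm light}(1+e^{-v_i})$. Each light coordinate switches on once and off once per revolution, at times independent of the other coordinates. So a given state $x$ is visited with probability at most $\rho_0(x)(1+\sum_i1/p_i)$. A union bound gives
$$1\le n^CNe^{-B}/\mathcal Z_0.$$
On $\Omega$ we have $\rho\ge e^{-B}/\mathcal Z$, and $\mathcal Z\le(1+e^{-L})^n\mathcal Z_0\le e\mathcal Z_0$. The claim follows.

**Step 2: entropy relative to $\rho$.** Let $g=\sqrt{d\nu/d\rho}$ on the whole cube. Let $\bar g(x,y)$ be the average of $g$ over the subcube spanned by $x$ and $y$.

Use the correspondence of §3. In each subcube with $\Lambda\ne\emptyset$, apply Proposition 5(c) with $\psi=g/\bar g$. Then sum over the subcubes. Here $\sigma\in\Lambda$ means $x,y\in\Omega$, and $\sigma\in U_i$ implies $x\in\Omega$, $y_i=1$ and $y-\mathbf e_i\in\Omega$. For fixed $x$, each of these conditions allows at most $N$ choices of $y$. Dividing by $N^2$ gives
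$$\mathbb E_{x\sim\nu,\,y\sim\pi}\log\frac{g(x)}{\bar g(x,y)}\le C\big(n\mathcal E(f)+\log n\big).$$
Let $\mathsf T$ be the operator in (F5) for $\rho$. By Step 1,
$$\mathbb E_{y\sim\pi}\bar g(x,y)\le n^C\,\mathbb E_{y\sim\rho}\bar g(x,y)=n^C\,\mathsf Tg(x).$$
Jensen's inequality now gives
$$\mathbb E_\nu\log(g/\mathsf Tg)\le C\big(n\mathcal E(f)+\log n\big).$$

Define $q\in(2,3]$ by $\frac12-\frac1q=\frac{\log2}{2\log(1+n^4)}$. By (F5), $\rho((\mathsf Tg)^q)\le1$. So (F2) gives $\mathbb E_\nu\log\mathsf Tg\le\mathrm{KL}(\nu\|\rho)/q$. Since $\mathbb E_\nu\log g=\mathrm{KL}(\nu\|\rho)/2$, we conclude that
$$\mathrm{KL}(\nu\|\rho)\le C\log n\,\big(n\mathcal E(f)+\log n\big).\tag{9}$$

**Step 3: returning to $\pi$.** We have $N\le\sum_xe^{B-v\cdot x}\le e^B\mathcal Z$. Hence
$$\mathrm{KL}(\nu\|\pi)=\mathrm{KL}(\nu\|\rho)+\mathbb E_\nu\log(N\rho)\le\mathrm{KL}(\nu\|\rho)+\mathbb E_\nu r+\sum_{i\text{ heavy}}v_i\,\nu(x_i=1).\tag{10}$$
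The last two terms vanish if $\theta=0$. Assume again that $\theta>0$.

**Step 4: the slack and the heavy items.** Let $\mathcal L$ flip each item with $v_i\le L/2$ at rate $v_i/\sinh v_i\le1$, whenever the flip stays in $\Omega$. Then $\langle f,-\mathcal Lf\rangle_\pi\le2\mathcal E(f)$.

If $r(x)\ge L/2$, all these flips are allowed. A direct calculation and (8) give
$$\frac{\mathcal Le^r}{e^r}=2\sum_{i:\,v_i\le L/2}v_i(x_i-p_i)\le2-2r\le0.$$
At every state, $\mathcal Le^r/e^r\le2v\cdot x\le2n$. So $W=1+e^{r-L}$ satisfies
$$-\mathcal LW/W\ge\tfrac12r\,\mathbf 1_{r\ge L}-2ne^{-L/2}.$$
By (F4),
$$\mathbb E_\nu[r;\,r\ge L]\le4\mathcal E(f)+4/n.\tag{11}$$
In particular, $\mathbb E_\nu r\le L+4\mathcal E(f)+4/n$.

If $i$ is heavy and $x\in\Omega$ has $x_i=1$, then $r(x-\mathbf e_i)\ge v_i>L$. Using $v_i\le n$,
$$v_i\,\nu(x_i=1)\le2\,\mathbb E_\nu[r;\,r\ge L]+\frac{2n}N\sum_{x\in\Omega:\,x_i=1}(f(x)-f(x-\mathbf e_i))^2.$$
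By (11), the sum over heavy $i$ is at most $12n\mathcal E(f)+8$. Substituting these bounds and (9) into (10) completes the proof. ∎

### 4.3 The mixing time

Fix a starting state $x$. Put $h_t=e^{-tn(I-\mathsf P)}(N\mathbf 1_x)$ and $u(t)=\log\pi(h_t^2)$. Then $u(0)\le n$ and $u'=-2\mathcal E(h_t)/\pi(h_t^2)$.

Since $\pi(h_t)=1$, Jensen's inequality gives $\operatorname{Ent}_\pi(h_t^2)\ge u\,\pi(h_t^2)$. Proposition 8 therefore yields
$$u'\le-\frac{2\,(u-C\log^2n)}{Cn\log n}.$$
So $u(t_0)\le C\log^2n+1$ at some time $t_0=O(n\log^2n)$. After that,
$$\operatorname{Var}_\pi h_{t_0+t}\le\exp\big(u(t_0)-2t/t_{\rm rel}\big).$$
As $t_{\rm rel}\le Cn$, the variance is at most $\varepsilon^2$ by time $Cn(\log^2n+\log(1/\varepsilon))$.

The kernel $\mathsf P$ is an average of orthogonal projections. Its eigenvalues $\lambda$ therefore lie in $[0,1]$ and satisfy $\lambda^k\le e^{-k(1-\lambda)}$. So the $L^2$ distance after $k$ steps is at most the continuous-time distance at time $k/n$. The $L^2$ distance bounds total variation, and Theorem 3 follows. ∎

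## 5. Heavy tails: proof of Theorem 4

The argument compares two effects. Enlarging the maximum by a factor $K$ costs a power of $K$. The slack this creates lets the other coordinates relax, which gains a factor exponential in $K$.

Constants $C'$ depend only on $c_0$ and $\varepsilon$. Ties between coordinates have probability zero. For $B\subset A$ put
$$\|f\|_B^2=\int_Bf^2\,d\mu,\qquad D(B)=\sum_i\int_B(f-\Pi_if)^2\,d\mu.$$
Both are additive in $B$, and $D(A)=p\,\mathcal E(f)$. Let $H(x)$ be the number of coordinates that are at least $a$. We first prove that every $f\in L^2(\pi)$ satisfies
$$\|f\|_A^2\le C'\big(D(A)+\|f\|^2_{\{H=1\}}\big).\tag{12}$$

**Two tools.** Let $\mathcal L_B$ resample each coordinate from $\mu_1$ at rate one, rejecting moves that leave $B$. A variance is at most the mean square deviation from any constant, so the Dirichlet form of $\mathcal L_B$ with respect to $\mu|_B$ is at most $D(B)$. By (F4),
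$$\int_Bf^2\,(-\mathcal L_BW/W)\,d\mu\le D(B).\tag{13}$$

For the second tool, let $z(x)$ be $x$ with its largest coordinate deleted. Let $J,J'$ be intervals and let $\mathcal R\subset\mathbb R^{n-1}$. Suppose that $y>\max z$ and $(y,z)\in A$ whenever $y\in J'$ and $z\in\mathcal R$. Put
$$B=A\cap\{M\in J,\ z\in\mathcal R\},\qquad B'=\{M\in J',\ z\in\mathcal R\}.$$
Then
$$\|f\|_B^2\le2D(B)+4\frac{\mu_1(J)}{\mu_1(J')}\big(\|f\|_{B'}^2+D(B')\big).\tag{14}$$
To prove this, fix $z$ and the position $i$ of the maximum. Then $g=\Pi_if$ does not depend on $x_i$. Use $f^2\le2(f-g)^2+2g^2$ on $B$, and $g^2\le2f^2+2(f-g)^2$ on $B'$. Integrate and sum over $i$.

**Step 1: several coordinates exceed $a$.** By Markov's inequality, $\bar F(a)\le1/n$. Take $B=\{H\ge1\}$ and $W=(3/2)^H$. Where $H\ge2$,
$$\frac{\mathcal L_BW}W=\tfrac12(n-H)\bar F(a)-\tfrac13H(1-\bar F(a))\le\frac{n-2}{2n}-\frac{2(n-1)}{3n}\le-\frac16.$$
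Where $H=1$, the ratio is at most $1/2$. So (13) gives
$$\|f\|^2_{\{H\ge2\}}\le6D(A)+3\|f\|^2_{\{H=1\}}.\tag{15}$$

**Step 2: the maximum is comparable to $a$.** Put $\gamma=\varepsilon/8$. Choose an integer $j\ge1$ so large that $K=2^j$ and $\rho=c_0^{j+1}$ satisfy
$$8\rho^{-2}\gamma^{-1}e^{-\gamma(K-2)}\le\tfrac12.\tag{16}$$
Let $d_0=0$, and choose $d_k$ with $\bar F(d_k)=\rho^k$. The doubling condition gives $d_{k+1}>Kd_k$.

Let $k_0\ge0$ be the largest index with $Kd_{k_0}\le\gamma a$. Then
$$\bar F(d_{k_0})\le\rho^{-1}\bar F(\gamma a/K)\le C'\bar F(a).$$
Apply (14) with $J=[d_{k_0},a)$, $J'=[a,\infty)$ and $\mathcal R=[0,a)^{n-1}$. This gives
$$\|f\|^2_{A\cap\{d_{k_0}\le M<a\}}\le C'\big(D(A)+\|f\|^2_{\{H=1\}}\big).\tag{17}$$

**Step 3: smaller maxima.** Put $J_k=[d_{k-1},d_k)$ and $A_k=A\cap\{M\in J_k\}$. Fix $1\le k\le k_0$, and write $d=d_k$ and $\Delta=a-\sum_iz_i$. Define
$$B''=\{M\in J_{k+2},\ z\in[0,d)^{n-1},\ \Delta\le Kd\}\subset A_{k+2},\qquad B'=B''\cap\{\Delta\le d\}.$$
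On $A_k$ we have $z\in[0,d)^{n-1}$ and $\Delta\le M<d$. So (14) gives
$$\|f\|_{A_k}^2\le2D(A_k)+4\rho^{-2}\big(\|f\|_{B'}^2+D(A_{k+2})\big).\tag{18}$$

Let $V=\exp(\gamma(1-\Delta/d))$ and $\mathcal L=\mathcal L_{B''}$. Moves of the largest coordinate within $B''$ do not change $V$. We have $e^x-1\le x+\gamma|x|$ for $|x|\le\gamma$. So moving $z_i$ to $y\in[0,d)$ changes $V$ by a relative amount at most
$$\frac\gamma d\big((1+\gamma)y-(1-\gamma)z_i\big).$$
It follows that $\mathcal LV/V\le\gamma a/d$ throughout $B''$.

If $\Delta\le(K-1)d$, every $y\in[0,d)$ is allowed. The last displayed expression is nonnegative for $y\ge d$, so we may integrate it over all $y$. Also $\sum_i z_i\ge a-Kd\ge(1-\gamma)a$. Therefore
$$\frac{\mathcal LV}V\le\frac{\gamma a}d\Big(\frac{1+\gamma}{1+\varepsilon}-(1-\gamma)^2\Big)\le-\frac{\gamma^2a}d\qquad\text{when }\Delta\le(K-1)d.$$

We have $V\ge1$ on $B'$, and $V\le e^{-\gamma(K-2)}$ where $\Delta>(K-1)d$. Apply (13) on $B''$ with $W=1+V$, and use $d\le a$:
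$$\|f\|_{B'}^2\le2\gamma^{-2}D(A_{k+2})+2\gamma^{-1}e^{-\gamma(K-2)}\|f\|^2_{A_{k+2}}.$$
Together with (16) and (18), this gives
$$\|f\|_{A_k}^2\le C'\big(D(A_k)+D(A_{k+2})\big)+\tfrac12\|f\|^2_{A_{k+2}}.$$
Sum over $1\le k\le k_0$, add (15) and (17), and absorb the term $\frac12\|f\|_A^2$. This proves (12).

**Conclusion.** Taking $f=1$ in (12) gives $p\le C'p_{\max}$.

The set $\{H=1\}$ is the disjoint union of the product sets
$$B_i=\{x_i\ge a,\ x_l<a\text{ for all }l\ne i\}.$$
A symmetric $f$ has the same mean $c$ on each of them. By (F1), $\|f-c\|_{B_i}^2\le D(B_i)$. Applying (12) to $f-c$ gives $\operatorname{Var}_\pi f\le C'\mathcal E(f)$.

The kernel $\mathsf P$ preserves symmetric functions. On symmetric functions of mean zero, its spectrum therefore lies in $[0,1-1/(C'n)]$.

The function $(p/p_{\max})\mathbf 1\{M\ge a\}$ is symmetric, with mean $1$ and variance $p/p_{\max}-1$ under $\pi$. Summing the geometric bound on its autocovariances over $nT$ steps gives
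$$\mathbb E_\pi(p\hat q-1)^2\le\frac{2C'}T\Big(\frac p{p_{\max}}-1\Big).$$
The starting law $\mu(\cdot\mid M\ge a)$ has density at most $p/p_{\max}\le C'$ with respect to $\pi$. So the same bound holds from that start, with a larger constant. ∎

## References

1. T. Gudmundsson, H. Hult. Markov chain Monte Carlo for computing rare-event probabilities for a heavy-tailed random walk. arXiv:1211.2207.
2. M. Dyer, A. Frieze, R. Kannan, A. Kapoor, L. Perkovic, U. Vazirani. A mildly exponential time algorithm for approximating the number of solutions to a multidimensional knapsack problem. *Combin. Probab. Comput.* 2 (1993), 271–284.
3. B. Morris, A. Sinclair. Random walks on truncated cubes and sampling 0‑1 knapsack solutions. *SIAM J. Comput.* 34 (2004), 195–226.
4. Y. Fei, R. Ferreira Pinto Jr. On the spectral expansion of monotone subsets of the hypercube. arXiv:2505.02685.
5. K. Kayibi, S. Pirzada, C. Rutherford. Mixing time of Markov chain of the knapsack problem. arXiv:1803.06914.
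6. Y. Chen, with an appendix by Y. Peres. Mixing time under monotone censoring. arXiv:2609.16515.
7. J. Blanchet, J. Liu. State-dependent importance sampling for regularly varying random walks. *Adv. Appl. Probab.* 40 (2008).
8. L. Chen, B. Ma, Y. Mao, G. Zhang. Approximately counting knapsack solutions in almost linear time. arXiv:2611.41067.
9. B. Rosén. On sampling with probability proportional to size. *J. Statist. Plann. Inference* 62 (1997).
10. S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities*. Oxford University Press, 2013, Chs. 3–4.
11. D. Bakry, I. Gentil, M. Ledoux. *Analysis and Geometry of Markov Diffusion Operators*. Springer, 2014, §5.1.
12. D. Bakry, F. Barthe, P. Cattiaux, A. Guillin. A simple proof of the Poincaré inequality for a large class of probability measures. *Electron. Commun. Probab.* 13 (2008).
13. R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
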